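\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\X{\mathbf{X}}
\def\1{\mathbf{1}}
\def\cL{\mathcal{L}}
\def\g{\mathfrak{g}}
\def\dd{\mathbf{d}}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\scal}[1]{\langle #1\rangle}

\title{The truncated signature of high level has no regular values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The level-$N$ signature maps paths in $\R^d$ onto the free nilpotent group $G^N(\R^d)$. We prove that for every $d\ge2$ and every $N\ge 4d^5+40$, each element of this group is the signature of a smooth path at which the differential of the signature is not onto. The path stays critical when perturbations by level-two smooth rough paths are allowed. Hence the Sard conjecture fails for free Carnot groups of every rank, including rank two, and it fails already for smooth controls satisfying the Goh condition. The proof determines exactly which signatures are attained by a class of singular loops attached to a bilinear covector. The result extends to quasi-geometric and branched rough paths.
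\end{abstract}

\tableofcontents

\section{Introduction}

The iterated integrals of a path $X:[0,1]\to\R^d$ up to level $N$ are computed by the Cartan development
\[
\dot\X_t=\X_t\otimes_N\dot X_t,\qquad \X_0=\1,
\]
in the free nilpotent group $G^N(\R^d)$. The terminal value $\Sig^N(X):=\X_1$ is the truncated signature of $X$. Bellingeri, Friz, Paycha and Preiß \cite{BFPP} replace $\dot X$ by an arbitrary smooth curve in the Lie algebra $\cL^N(\R^d)$. The resulting \emph{smooth rough paths} form a vector space, whose canonical sum is the addition of these curves. The derivative of $\X\mapsto\X_1$ in the direction of a curve $\mathfrak y$ is
\begin{equation}\label{eq:derivative}
\Big(\int_0^1\Ad_{\X_t}\mathfrak y(t)\,dt\Big)\otimes_N\X_1 ,
\end{equation}
so on this vector space the signature is a submersion everywhere.

For ordinary paths, $\mathfrak y$ must take values in $\R^d$. The signature is still onto by Chow's theorem, but it now has critical points. By \eqref{eq:derivative}, these are the paths for which some non-zero linear form annihilates $\Ad_{\X_t}\R^d$ for all $t$. They are called \emph{singular}, or \emph{abnormal}. An element $g$ is a \emph{regular value} if no singular path has signature $g$. In that case the $H^1$ paths with signature $g$ form a submanifold, and the implicit function theorem and the Lagrange multiplier rule apply at each of them. It is natural to ask whether a typical signature is a regular value.

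\medskip
{\bf The Sard conjecture.} The map $\Sig^N$ is the endpoint map of the free Carnot group of rank $d$ and step $N$. The conjecture, attributed to Zhitomirskii and Montgomery \cite[Sec.~10.2]{Mon}, says that the critical values of any sub-Riemannian endpoint map form a null set. Agrachev \cite[Problem III]{Agr} asked whether there is always at least one regular value. Le Donne, Montgomery, Ottazzi, Pansu and Vittone \cite{LMOPV} proved the conjecture in step two and for $G^4(\R^2)$ and $G^3(\R^3)$, and they listed the larger free groups as open. Further classes of groups are treated in \cite{BV,BNV}. The conjecture holds for all rank-two polarizations of metabelian groups \cite{LLNPR}. It also holds in every Carnot group if one restricts to piecewise entire controls \cite{LRT1}.

{\bf Smooth counterexamples.} Lerario, Rizzi and Tiberio \cite{LRT2} recently constructed a smooth rank-two distribution on $\R^4$ whose endpoint map has no regular values. It is neither equiregular nor real-analytic. Wang and Zelenko \cite{WZ} built on this construction to obtain an equiregular counterexample. In these examples the distribution is designed for the purpose. For the signature there is no such freedom. Even a counterexample in some other Carnot group would not decide the free case: singular paths lift from a quotient, but the endpoints of the lifts may well form a null set.

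\medskip
We prove that the conjecture fails for the signature, at every point of the group.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $N\ge4d^5+40$. For every $g\in G^N(\R^d)$ there are a $C^\infty$ path $X:[0,1]\to\R^d$ with $\Sig^N(X)=g$ and a non-zero linear form $\lambda$ on $\cL^N(\R^d)$ such that
\begin{equation}\label{eq:goh}
\lambda(\Ad_{\X_t}Y)=0\qquad\text{for all }t\in[0,1],\ Y\in\R^d\oplus[\R^d,\R^d].
\end{equation}
In particular, $\Sig^N$ has no regular values.
\end{theorem}

The part of \eqref{eq:goh} involving $[\R^d,\R^d]$ is known as the Goh condition. By \eqref{eq:derivative}, it says that $X$ remains critical under canonical sums with level-two smooth rough paths, such as pure area paths.

Here is the idea for $d=2$. We take two $\R^2$-valued line integrals $u,v$, each of degree about $N/2$, and consider the signature coordinate $\int\scal{u,dv}$. Its critical paths follow a rose-shaped algebraic curve whose coefficients are the current values of $(u,v)$. At the centre of the rose, the path may choose any petal. When $(u,v)$ is large, one petal changes it only slightly in relative terms, so long words in the petals approximate a control system on $\R^4$. This system is controllable. In particular it can shrink $(u,v)$, and an infinite self-similar word brings $(u,v)$ to zero in finite length. The signatures of the closed loops obtained in this way form a Lie group. We show that this group, inside a space of dimension about $d^N/N$, is cut out by a number of equations that does not grow with $N$. The rose has about $N$ parameters, and these can be chosen so that any given loop signature satisfies the equations.

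Several ingredients have precedents. That infinitely many small critical pieces can add up to a continuum of critical values goes back to Kupka \cite{Kup}. Our infinite words resemble Fuller's chattering controls \cite{Ful}. Section \ref{sec:null} is in the spirit of Ilyashenko's theorem on polynomial forms with vanishing periods \cite{Ily}. Hakavuori \cite{Hak} used a dimension count in high step to find abnormal covectors, as we do in Lemma \ref{lem:choice}.

\medskip
The main steps and consequences are located as follows.
\begin{itemize}
\item Section \ref{sec:singular} introduces the singular paths we use. Section \ref{sec:petals} constructs many closed ones by averaging.
\item Propositions \ref{prop:planar} and \ref{prop:null} classify the polynomial forms whose integrals vanish on all these loops. Theorem \ref{thm:group} deduces the equations for their signatures, and Theorem \ref{thm:main} follows.
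\item Corollary \ref{cor:quotient} shows that the metabelian hypothesis in \cite{LLNPR} cannot be relaxed to a two-step nilpotent commutator subgroup. Theorem \ref{thm:hopf} covers quasi-geometric and branched rough paths.
\end{itemize}
We have not tried to optimize the bound on $N$. We make no claim that our paths minimize length, so the minimizing Sard conjecture is not addressed.

\section{Singular paths of a bilinear covector}\label{sec:singular}

\subsection{Definitions and basic facts}

Write $G=G^N(\R^d)$ and $\g=\cL^N(\R^d)$, and omit the sign $\otimes_N$. A \emph{path} is a $C^\infty$ map $X:[0,1]\to\R^d$ with $X_0=0$ whose derivatives all vanish at both ends. Every piecewise smooth curve from $0$ can be reparametrized as a path, and concatenations of paths are paths. A \emph{loop} is a path with $X_1=0$.

Let $\delta_r$, $r>0$, be the dilations of $G$. A polynomial function $f$ on $G$ has \emph{weight} $n$ if $f\circ\delta_r=r^nf$. Let $D_i$ be the left-invariant vector field generated by $e_i$, so that $df(\X_t)=\sum_iD_if(\X_t)\,dX^i_t$. We use four standard facts.
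\begin{itemize}
\item[(G1)] Every $g\in G$ is the signature of a path \cite[Thm.~7.28]{FV}. The signatures of loops form the commutator subgroup $G'$.
\item[(G2)] If $f$ has weight $n<N$, then $\int_0^1f(\X_t)\,dX^i_t$ is a polynomial of weight $n+1$ in $\X_1$. This follows from the shuffle identity.
\item[(G3)] A polynomial map between positively graded vector spaces which commutes with dilations and has invertible differential at $0$ has a polynomial inverse. Indeed, such a map is block triangular.
\item[(G4)] A dilation-invariant subgroup of $G$ equals $\exp\mathfrak h$ for a graded subalgebra $\mathfrak h$. Indeed, it is arcwise connected, hence a connected Lie subgroup by Yamabe's theorem \cite{Yam}.
\end{itemize}

From now on $N\ge 4d^5+40$, and
\[
a=\lfloor (N-1)/2\rfloor,\qquad b=a+1,\qquad\text{so that } a+b\le N\le 2a+2 .
\]
Points of $\R^d$ are written $\xi=(p,z)$, with $p=(x,y)\in\R^2$ and $z\in\R^{d-2}$. Put $\varpi=x\,dy-y\,dx$. For a binary form $f$, that is, a homogeneous polynomial in $p$, we have
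\begin{equation}\label{eq:curl}
d(f\varpi)=(\deg f+2)\,f\,dx\wedge dy .
\end{equation}

A \emph{triple} consists of non-zero real binary forms $F,Q,R$ with
\[
\deg F\le2,\qquad \deg FQ=a-3,\qquad \deg FR=b-3 .
\]
(The factor $F$ is needed only to reach some special $g$.) A \emph{state} is a point $m=(u,v)$ of $E=\R^2\times\R^2$. To a triple we attach an $E$-valued one-form and a polynomial,
\begin{equation}\label{eq:P}
\theta=(FQ\,p\,\varpi,\ FR\,p\,\varpi),\qquad
P(p,m)=b\,R(p)\scal{u,p}-a\,Q(p)\scal{v,p}.
\end{equation}
We give $\xi,u,v$ the weights $1,a,b$, and set $\delta_r(u,v)=(r^au,r^bv)$. Then $P$ has weight
\begin{equation}\label{eq:nP}
n_P=a+\deg R+1=2a-1-\deg F\ \ge\ N-5 .
\end{equation}

\begin{definition}
Given $m_0\in E$, the state along a path $X=(p,z)$ is $m_t=m_0+\int_{X|_{[0,t]}}\theta$. The path is {\bf admissible} if $P(p_t,m_t)=0$ for all $t$. We then say that it {\bf leads from $m_0$ to $m_1$}. Unless stated otherwise, $m_0=0$.
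\end{definition}

Admissible loops can be reversed, and they can be concatenated when their states match. If $X$ leads from $m_0$ to $m_1$, then $rX$ leads from $\delta_rm_0$ to $\delta_rm_1$.

\subsection{Admissible paths are singular}

By (G2), the final state $m=(u,v)$ and the integral $\Phi=\int_0^1\scal{u_t,dv_t}$ are polynomial functions on $G$. For $h\in G'$ and $g\in G$, concatenation gives
\begin{equation}\label{eq:heis}
m(hg)=m(h)+m(g),\qquad \Phi(hg)=\Phi(h)+\Phi(g)+\scal{u(h),v(g)} .
\end{equation}
In particular, $(m,\Phi)$ is a homomorphism from $G'$ to a Heisenberg group.

\begin{proposition}\label{prop:singular}
Let $X$ be an admissible path leading from the state $0$ to the state $0$, and let $g=\Sig^N(X)$. Then $\lambda(Y)=\partial_\varepsilon|_{\varepsilon=0}\Phi(\exp(\varepsilon Y)g)$ is non-zero and satisfies \eqref{eq:goh}.
\end{proposition}

\begin{proof}
By \eqref{eq:curl}, $d\theta=(aFQp,\,bFRp)\,dx\wedge dy$. Its four components are linearly independent, so the homomorphism $m:G'\to E$ is onto. Take elements of $G'$ with states $(e_1,0)$ and $(0,e_1)$. Their commutator $h$ has $m(h)=0$ and $\Phi(h)=1$. By \eqref{eq:heis}, $\lambda(\log h)=1$.

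Put $\lambda_t(Y)=\lambda(\Ad_{\X_t}Y)=\partial_\varepsilon|_{\varepsilon=0}\Phi(\X_t\exp(\varepsilon Y)\X_t^{-1}g)$, and let $Y=[e_i,e_j]$. Replace $X|_{[0,t]}$ by a path with signature $\X_t\exp(\varepsilon Y)$. This does not move the point $X_t$, so it does not change the increments of the state after time $t$. The total increment of $v$ after time $t$ is $-v_t$. Therefore
\[
\lambda_t([e_i,e_j])=\big([D_i,D_j]\Phi\big)(\X_t)-\big\langle ([D_i,D_j]u)(\X_t),v_t\big\rangle .
\]
We have $D_i\Phi=\scal{u,D_iv}$. The expression $\scal{D_iu,D_jv}$ is symmetric in $i,j$, because all components of $\theta$ are multiples of $\varpi$. Hence $[D_i,D_j]\Phi=\scal{u,[D_i,D_j]v}$. Since $[D_i,D_j]m=d\theta(e_i,e_j)$, we obtain
\[
\lambda_t([e_i,e_j])=F(p_t)\,P(p_t,m_t)\,(dx\wedge dy)(e_i,e_j)=0 .
\]
It follows that $\partial_t\lambda_t(e_i)=\lambda_t([\dot X_t,e_i])=0$. Finally, $\lambda_1(e_i)=D_i\Phi(g)=0$ because $u(g)=0$.
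\end{proof}

\section{Petals and their averaged dynamics}\label{sec:petals}

All paths in this section lie in the plane $z=0$.

\subsection{The averaged control system}

For a binary form $A$ we write $A[s]=A(1,s)$. For a vector $u=(u_x,u_y)$ we write $u[s]=u_x+u_ys$. We often drop $[s]$ in formulas that depend on $s$. We identify binary quadratic forms with polynomials in $s$ of degree at most two. Set
\[
W(s)=\frac{a\,Q[s]}{b\,R[s]},\qquad \rho(s,m)=W(s)\,\frac{v[s]}{u[s]} .
\]
By \eqref{eq:P}, the point $p=\rho(s,m)\,(1,s)$ satisfies $P(p,m)=0$. Along any curve of the form $p=\rho\,(1,s)$ we have $\varpi=\rho^2ds$.

\begin{definition}\label{def:good}
A triple is {\bf good} if $Q$ and $R$ are coprime, $R(0,1)\ne0$, and there are five disjoint compact intervals $I_1,\dots,I_5$ of positive length with the following properties.
\begin{itemize}
\item[(i)] $F[s]R[s]$ has no zero on $I_j$. The function $W$ vanishes at the ends of $I_j$ and is positive in between.
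\item[(ii)] $|I_j|<\Delta/(4N)$, where $\Delta$ is the least distance between two of the intervals.
\end{itemize}
\end{definition}

Until Section \ref{sec:choice} we fix a good triple. Let $\mathcal C$ be the open convex cone of all $u\in\R^2$ with $u[s]>0$ on every $I_j$, and let $\Omega=\mathcal C\times\mathcal C$. For $m\in\Omega$, the closed curve $s\mapsto\rho(s,m)(1,s)$, $s\in I_j$, is the $j$-th \emph{frozen petal}. The integral of $\theta$ along it defines a smooth vector field on $\Omega$,
\[
V_j(m)=\int_{I_j}\Theta(s,m)\,ds,\qquad \Theta=\big(\rho^aFQ\,(1,s),\ \rho^bFR\,(1,s)\big).
\]
We have $\rho R=\frac ab\,Qv/u$. So for a covector $\psi=(\eta,\zeta)\in E^*$,
\begin{equation}\label{eq:L}
\psi\cdot V_j(m)=L_j^m\big(\eta u+\tfrac ab\,\zeta v\big),\qquad\text{where}\quad
L_j^m(\pi)=\int_{I_j}W^aFQ\;\frac{v^a\,\pi}{u^{a+1}}\,ds .
\end{equation}
The integral $L_j^m$ also makes sense for complex $m$, as long as $u[s]$ has no zero on $I_j$.

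\begin{lemma}\label{lem:rank}
Let $u,v\in\C^2\setminus\{0\}$, and let $\pi\ne0$ be a complex polynomial of degree at most two. There is a $j$ such that $u[s]$ has no zero on $I_j$ and $L^m_j(\pi)\ne0$.
\end{lemma}

\begin{proof}
Together, $u[s]$, $v[s]$ and $\pi$ have at most four complex zeros. So some $I_j$ is at distance at least $\Delta/2$ from all of them. On this interval the argument of each linear factor varies by at most $2|I_j|/\Delta<1/(2N)$. The function $v^au^{-a-1}\pi$ has at most $2a+3\le2N$ such factors, so its argument varies by less than $1$. The real factor $W^aFQ$ has constant sign inside $I_j$. Hence the integral is not zero.
\end{proof}

A \emph{trajectory} is a solution $\sigma:[0,T]\to\Omega$ of
\[
\dot\sigma=\sum_{j=1}^5c_j(t)\,V_j(\sigma)
\]
with piecewise constant real controls $c_j$. Consider the one-form
\[
\vartheta=b\scal{u,dv}-a\scal{v,du}
\]
on $E$. Its differential is a constant symplectic form, and $\vartheta_m\cdot\theta=FP\varpi$. Let $\Omega^\pm$ be the part of $\Omega$ where $\pm\det(u,v)>0$. Polar coordinates on $\mathcal C$ show that both parts are connected.

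\begin{lemma}\label{lem:control}
On $\Omega^\pm$ the fields $V_j$ span $\ker\vartheta$. Any two points of $\Omega$ are joined by a trajectory.
\end{lemma}

\begin{proof}
By \eqref{eq:L} and Lemma \ref{lem:rank}, a covector $(\eta,\zeta)$ annihilates all $V_j(m)$ exactly when $\eta u+\frac ab\zeta v=0$. If $u$ and $v$ are independent, this means that $(\eta,\zeta)$ is a multiple of $(-av,bu)=\vartheta_m$. This proves the first claim. A symplectic form on $\R^4$ vanishes on no hyperplane, so $\ker\vartheta$ is bracket generating. Chow's theorem therefore joins any two points of $\Omega^+$, and any two points of $\Omega^-$.

At a point with $v=\kappa u$, $\kappa>0$, we have $V_j=(q_j,\frac ab\kappa q_j)$, where $q_j\neq0$ has its slope in $I_j$. The derivative of $\det(u,v)$ along $V_j$ is $\kappa(1-\frac ab)\det(q_j,u)$, which is non-zero for some $j$. So such a point is joined to both $\Omega^+$ and $\Omega^-$.
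\end{proof}

\subsection{Averaging and return to the zero state}

\begin{definition}
A {\bf form} is an expression $\alpha=\sum_iA_i(\xi,m)\,d\xi^i$ with polynomial coefficients, where $d\xi^i$ has weight one. It is {\bf planar} if it involves neither $z$ nor $dz$. Its integral along a path with a given initial state is $\int\alpha=\int_0^1\sum_iA_i(X_t,m_t)\,dX_t^i$. The form is {\bf null} if $\int\alpha=0$ along every admissible loop leading from $0$ to $0$.
\end{definition}

For the rest of this section, fix a planar form $\alpha$ of weight $n\ge1$ and of degree at most $k$ in $m$. Let $\alpha_k$ be its part of degree $k$ in $m$. For $m\in\Omega$, let $B_j(m)$ be the integral of $\alpha_k(\,\cdot\,,m)$ along the $j$-th frozen petal, with $m$ held fixed.

The function $\rho(s,m)$ does not change when $m$ is multiplied by a scalar $\mu>0$. Suppose that $\sigma:I_j\to\Omega$ solves
\begin{equation}\label{eq:petal}
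\frac{d\sigma}{ds}=\frac1\mu\,\Theta(s,\sigma).
\end{equation}
Then $p(s)=\rho(s,\sigma(s))(1,s)$ is an admissible loop with state $\mu\sigma(s)$, after a fixed change of parameter which is flat at both ends. We call it a \emph{petal}. We may solve \eqref{eq:petal} from either end of $I_j$. For initial values in a compact subset of $\Omega$ and large $\mu$, the solution exists on all of $I_j$ and depends smoothly on the initial value. The petal is then $O(1/\mu)$-close in $C^1$ to the frozen petal. Hence one petal changes the pair $(\sigma,\mu^{-k-1}\int\alpha)$ by
\begin{equation}\label{eq:step}
\pm\mu^{-1}\big(V_j(\sigma),B_j(\sigma)\big)+O(\mu^{-2}),
\end{equation}
uniformly on compact sets. Both $j$ and the sign are ours to choose. A \emph{chain} is a finite concatenation of petals with matching states.

\begin{lemma}\label{lem:average}
Let $\sigma:[0,T]\to\Omega$ be a trajectory with controls $c_j$, and let $\varepsilon>0$. There are a neighbourhood $U$ of $\sigma_0$, a compact set $\Omega_0\subset\Omega$ and a constant $C$ with the following property. For all large $\mu$ and all $\sigma'\in U$, some chain of at most $C\mu$ petals, each starting in $\mu\Omega_0$, leads from $\mu\sigma'$ to a state $\mu\sigma''$ and satisfies
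\[
|\sigma''-\sigma_T|<\varepsilon,\qquad
\Big|\mu^{-k-1}\int\alpha-\int_0^T\sum_jc_jB_j(\sigma_t)\,dt\Big|<\varepsilon .
\]
\end{lemma}

\begin{proof}
Solutions depend continuously on the controls and on the initial point. We may therefore assume that on each interval of constancy $c_j=n_j/q$, with integers $n_j$ and $q>0$. Run $|n_j|$ petals of type $j$, with the sign of $n_j$, for $j=1,\dots,5$. By \eqref{eq:step}, this is one Euler step of size $q/\mu$ for the smooth field $\sum_jc_j(V_j,B_j)$, up to an error $O(\mu^{-2})$. We need $O(\mu)$ steps, and the lemma follows from the convergence of Euler's method.
\end{proof}

\begin{lemma}\label{lem:return}
Let $\Omega_1\subset\Omega$ be a closed ball. There is a constant $C$ such that, for all large $\mu$ and all $\sigma\in\Omega_1$, some admissible loop leads from $\mu\sigma$ to $0$ and satisfies $|\int\alpha|\le C\mu^{k+1}$.
\end{lemma}

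\begin{proof}
By Lemma \ref{lem:control}, each point of $\Omega_1$ is joined by a trajectory to an interior point of $\delta_{1/2}\Omega_1\subset\Omega$. Apply Lemma \ref{lem:average} and cover $\Omega_1$ by finitely many of the neighbourhoods $U$. For all large $\mu$, every state in $\mu\Omega_1$ is then led into $\delta_{1/2}(\mu\Omega_1)$ by a chain of $O(\mu)$ petals. These petals start in $\mu\Omega_0$, for one compact set $\Omega_0$. Along such a chain $|\int\alpha|\le C'\mu^{k+1}$, with $C'$ independent of $\mu$ and of the initial state.

Fix such a $\mu$. Starting from $\sigma^0=\sigma$, we obtain points $\sigma^i\in\Omega_1$ and chains $X^i$ leading from $\mu\sigma^i$ to $\delta_{1/2}(\mu\sigma^{i+1})$. The states of the loops
\[
X^0,\quad 2^{-1}X^1,\quad 2^{-2}X^2,\quad\dots
\]
match and tend to $0$. Concatenate all of them, running the $i$-th loop during a time proportional to $(i+1)^{-2}$.

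The $X^i$ are bounded in every $C^l$ norm, uniformly in $i$. So the $l$-th derivative of the concatenation is $O(2^{-i}(i+1)^{2l})$ on the $i$-th piece. The concatenation is therefore smooth and flat at the final time. It is an admissible loop leading to $0$, and $|\int\alpha|\le\sum_i2^{-in}C'\mu^{k+1}\le2C'\mu^{k+1}$.
\end{proof}

\begin{proposition}\label{prop:closed}
If $\alpha$ is null, then $\int_0^T\sum_jc_jB_j(\sigma_t)\,dt=0$ for every closed trajectory.
\end{proposition}

\begin{proof}
Call this integral $J$. Let $\Omega_1$ be a closed ball in $\Omega$ centred at $\sigma_0$, and let $C$ be its constant from Lemma \ref{lem:return}. Run through the trajectory $M$ times and apply Lemma \ref{lem:average}. For large $\mu$ we get a chain between two states in $\mu\Omega_1$ with $|\mu^{-k-1}\int\alpha-MJ|<1$. By Lemma \ref{lem:return}, both ends can be connected to the state $0$. Since $\alpha$ is null, $|MJ|\le2C+1$. This holds for every $M$, so $J=0$.
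\end{proof}

\section{Classification of null forms}\label{sec:null}

For a polynomial $\phi(\xi,m)$, put $\dd\phi=d_\xi\phi+\partial_m\phi\cdot\theta$. Along any path, $\int\dd\phi$ is the increment of $\phi(X_t,m_t)$. So $\dd\phi$ is null, and so is $P\beta$ for every form $\beta$. We show that up to weight $N$ there are no other null forms.

\subsection{Planar forms}

\begin{proposition}\label{prop:planar}
Every planar null form of weight $n\le N$ equals $P\beta+\dd\phi$ for a planar form $\beta$ and a polynomial $\phi(p,m)$.
\end{proposition}

\begin{proof}
Let $k$ be the degree of $\alpha$ in $m$, and let $\alpha_k$ and $B_j$ be as in Section \ref{sec:petals}. Since $n\le2a+2$, we have $k\le2$. Put $h=n-ka$. By \eqref{eq:curl}, every planar form can be written as $d_p\phi+f\varpi$ with a unique polynomial $f(p,m)$. Its integral along the $j$-th frozen petal is
\begin{equation}\label{eq:flux}
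\int_{I_j}f(\rho,s\rho,m)\,\rho^2\,ds .
\end{equation}

\emph{Step 1. There is a polynomial map $\psi:E\to E^*$, homogeneous of degree $k$, such that $B_j=\psi\cdot V_j$ and the form $\psi\cdot\theta$ has weight $n$. If $k=2$, then $\psi=0$.}

If $\sum_jc_jV_j(m)=0$, the constant curve at $m$ is a closed trajectory. Then $\sum_jc_jB_j(m)=0$ by Proposition \ref{prop:closed}. So for each $m\in\Omega$ there is a covector taking the value $B_j(m)$ on $V_j(m)$, for all $j$. By \eqref{eq:L},
\begin{equation}\label{eq:pi}
B_j(m)=L_j^m(\pi_m)
\end{equation}
for a binary quadratic form $\pi_m$. It is unique by Lemma \ref{lem:rank}. When $v=u$, it is divisible by $\scal{u,p}$.

We extend $\pi_m$ to complex states. Let $U_j$ be the set of $u\in\C^2$ such that $u[s]$ has no zero on $I_j$. By \eqref{eq:L} and \eqref{eq:flux}, the row
\[
\big(L_j^m(1),\,L_j^m(s),\,L_j^m(s^2),\,B_j(m)\big)
\]
is holomorphic on $U_j\times\C^2$. Any intersection of the $U_j$ is connected, since it is a $\C^*$-bundle over a sphere with slits. The determinant of any four rows vanishes on $\Omega$ by \eqref{eq:pi}, hence wherever it is defined.

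If $u,v\ne0$, at least four rows are defined at $m$. By Lemma \ref{lem:rank}, the first three columns of the matrix of all defined rows have rank three. So \eqref{eq:pi}, imposed for all $j$ with $u\in U_j$, has a unique solution $\pi_m$. By Cramer's rule it is holomorphic on $(\C^2\setminus\{0\})^2$. The complement of this set has codimension two, so $m\mapsto\pi_m$ extends to an entire function on $\C^4$.

Replace $(u,v)$ by $(ru,r'v)$, with $r,r'>0$. This dilates the frozen petals by $r'/r$. A term of $\alpha_k$ of degree $i$ in $v$ has weight $h-i$ in $(p,dp)$. Thus $B_j$ is multiplied by $(r'/r)^hr^k$, while $L_j^m$ is multiplied by $(r'/r)^ar^{-1}$. It follows that $\pi_m$ is a polynomial in $(u,v)$ of bidegree
\[
(k+1-l,\ l),\qquad l=h-a=n-(k+1)a .
\]
It vanishes unless $0\le l\le k+1$. In particular it vanishes if $k=2$.

By \eqref{eq:L}, it remains to show that the polynomial $\pi_{(u,v)}(p)$ lies in the ideal generated by $\scal{u,p}$ and $\scal{v,p}$. The coefficients can then be taken homogeneous in each of $p,u,v$, and they define $\psi$.

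The polynomial $\pi_{(u,u)}(p)$ vanishes on an open piece of the irreducible real quadric $\scal{u,p}=0$. So it equals $\scal{u,p}\,\zeta(p,u)$ for a polynomial $\zeta$. This settles the cases $l=0$ and $l=k+1$, where $\pi_m$ depends on only one of $u,v$. In the remaining case $k=l=1$, the difference $\pi_{(u,v)}-\scal{v,p}\zeta(p,u)$ is bilinear and alternating in $(u,v)$. It is therefore $\det(u,v)$ times a quadratic form in $p$. Such a product lies in the ideal, because
\[
x\det(u,v)=v_y\scal{u,p}-u_y\scal{v,p},\qquad y\det(u,v)=u_x\scal{v,p}-v_x\scal{u,p}.
\]

\emph{Step 2. As a one-form on $E$, $\psi=c\,\vartheta+d\phi_0$ for a constant $c$ and a polynomial $\phi_0(m)$.}

This is clear unless $k=1$, and then $d\psi$ is a constant two-form. Let $\tau$ be the last coordinate on $\Omega^+\times\R$. By Lemma \ref{lem:control}, the fields $(V_j,B_j)$ span the common kernel of $\vartheta$ and $d\tau-\psi$. Suppose that $d\vartheta$ and $d\psi$ have independent restrictions to $\ker\vartheta_m$ for some $m\in\Omega^+$. Then these fields are bracket generating on $U\times\R$, for a connected neighbourhood $U$ of $m$. Chow's theorem joins $(m,0)$ to $(m,1)$, which contradicts Proposition \ref{prop:closed}.

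So for each $m\in\Omega^+$ there is a real $c$ with
\begin{equation}\label{eq:wedge}
(d\psi-c\,d\vartheta)\wedge\vartheta_m=0 .
\end{equation}
The form $d\psi-c\,d\vartheta$ is then degenerate, which leaves at most two values of $c$. For each of them, \eqref{eq:wedge} is a linear condition on $m$. Two proper subspaces cannot cover $\Omega^+$, so one value of $c$ works for all $m\in E$. Since $\vartheta_m$ runs through all of $E^*$, we get $d\psi=c\,d\vartheta$.

\emph{Step 3. A planar form of weight $n$, homogeneous of degree $k$ in $m$, whose integrals along all frozen petals vanish, equals $P\beta+d_p\phi$.}

We use \eqref{eq:flux} on $I_1$ with $u[s]=s-t$ and $v[s]=s-t'$, where $t,t'$ are large and negative. We need the following observation. Let $K$ be continuous, let $i\geq 1$, and suppose that $\int_{I_1}K(s)(s-t)^{-i}ds=0$ for all such $t$. Expanding in $1/t$ shows that all moments of $K$ vanish, so $K=0$.

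If $k=0$, then $f$ is a binary form of degree $h-2$, and $\int fW^hv^hu^{-h}ds=0$. Hence $f=0$. If $k=2$, then $f$ has weight at most $2a$, so it depends only on $u$. Then $f\int\rho^2ds=0$, and again $f=0$.

Let $k=1$. We may assume $h\ge2$, since otherwise $f=0$. Write
\[
f=u_xA_1+u_yA_2+v_xC_1+v_yC_2,
\]
with binary forms $A_i$ of degree $h-2$ and $C_i$ of degree $h-3$. View them as polynomials in $s$, and put $A_0=A_2-sA_1$ and $C_0=C_2-sC_1$. Then \eqref{eq:flux} equals $\int(K_0u^{-h}+K_1u^{1-h})\,ds$, where
\[
K_0=W^hv^hA_0,\qquad K_1=W^hv^hA_1+W^{h-1}v^{h-1}(C_0+vC_1).
\]
The function $K_0$ vanishes at the ends of $I_1$. Integration by parts and the observation above give $K_0'+(h-1)K_1=0$. Since $t'$ is arbitrary, the coefficients of $v^{h-1}$ and $v^h$ vanish separately:
\begin{align}
hWA_0+(h-1)C_0&=0,\label{eq:first}\\
hW'A_0+WA_0'+(h-1)(WA_1+C_1)&=0.\label{eq:second}
\end{align}

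Put $e=h-1-\deg R=n-n_P$. The polynomial $R[s]$ has degree exactly $\deg R$ and is coprime to $Q[s]$. By \eqref{eq:first}, $A_0=RS_0$ for a polynomial $S_0$ of degree at most $e$. Now \eqref{eq:second} becomes
\[
(h-1)\,\frac{Q\,(A_1-R'S_0)}{R}+hQ'S_0+QS_0'+\frac ba\,(h-1)\,C_1=0 .
\]
Hence $A_1=R'S_0+RS_1$ with $\deg S_1\le e-1$. By \eqref{eq:first} and \eqref{eq:second}, the pair $(S_0,S_1)$ determines $f$. In particular $f=0$ if $e<0$.

Let $e\ge0$. The polynomial $A_2=(R+sR')S_0+sRS_1$ has degree at most $h-2$, so its coefficient of $s^{h-1}$ vanishes. This is a non-trivial linear condition on $(S_0,S_1)$. The possible $f$ therefore form a space of dimension at most $(e+1)+e-1=2e$.

On the other hand, the one-forms $\beta$ in $p$ alone of weight $e$ form a space of dimension $2e$, and $P\beta$ vanishes along every frozen petal. So it suffices to show that $d_p(P\beta)=0$ implies $\beta=0$. If $d_p(P\beta)=0$, then $xQ\beta$ and $yQ\beta$ are closed. This gives $\varpi\wedge\beta=0$, so $\beta$ is a polynomial multiple of $\varpi$. Then \eqref{eq:curl}, applied to $xQ\beta$, gives $\beta=0$.

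\emph{Step 4. Conclusion.} Apply Step 3 to $\alpha_k-\psi\cdot\theta$. By Step 2, $\psi\cdot\theta=cFP\varpi+\dd\phi_0$. Hence
\[
\alpha_k=P(\beta+cF\varpi)+\dd\phi_0+d_p\phi,
\]
and each term can be taken of weight $n$ and of degree $k$ in $m$. The form $\alpha-P(\beta+cF\varpi)-\dd(\phi_0+\phi)$ is null and has weight $n$. Its degree in $m$ is less than $k$, and it is zero if $k=0$. The proposition follows by induction on $k$.
\end{proof}

\subsection{Forms in any dimension}

\begin{proposition}\label{prop:null}
Every null form of weight $n\le N$ equals $P\beta+\dd\phi$ for a form $\beta$ and a polynomial $\phi(\xi,m)$.
\end{proposition}

\begin{proof}
Let $\Sigma\subset\R^2\times E$ be the set of final values $(p_1,m_1)$ of admissible planar paths with $m_0=0$. By Lemma \ref{lem:return} and time reversal, loops reach an open set of states. Following \eqref{eq:petal} from these states, we reach $(\rho(s,m)(1,s),m)$ for an open set of pairs $(s,m)$ with $\rho>0$. So $\Sigma$ contains a five-dimensional submanifold of the hypersurface $P=0$. The polynomial $P$ is irreducible, because it is linear in $m$ and its coefficients have no common factor. Therefore every polynomial that vanishes on $\Sigma\times\R^{d-2}$ is divisible by $P$.

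Admissibility imposes no condition on $z$. Let $\alpha^z$ be the part of $\alpha$ containing the differentials $dz^i$. Go to a point of $\Sigma$, run any loop in $z$, and retrace the planar path. Since $\alpha$ is null, $d_z\alpha^z$ vanishes on $\Sigma\times\R^{d-2}$, so it is divisible by $P$. The homotopy operator of the Poincar\'e lemma in $z$ commutes with multiplication by $P(p,m)$. Hence $\alpha^z=d_z\phi+P\beta$. After subtracting $\dd\phi+P\beta$, we may assume that
\[
\alpha=\sum_\nu z^\nu\alpha_\nu
\]
with planar forms $\alpha_\nu$ of weight at most $N$.

The form $\alpha_0$ is null. Next, follow an admissible planar path at height $0$, move to height $z$, retrace the path at that height, and move back to height $0$. This shows that for $\nu\ne0$, the integral of $\alpha_\nu$ vanishes along every admissible planar path with $m_0=0$.

By Proposition \ref{prop:planar}, $\alpha_\nu=P\beta_\nu+\dd\phi_\nu$ for all $\nu$, where $\phi_\nu(0,0)=0$. For $\nu\neq0$ the polynomial $\phi_\nu$ vanishes on $\Sigma$, so it is divisible by $P$. Then $z^\nu\dd\phi_\nu=\dd(z^\nu\phi_\nu)-\phi_\nu\,d(z^\nu)$ has the required form.
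\end{proof}

\section{The signatures of admissible loops}

\subsection{The equations of the loop group}

Let $H\subset G'$ be the set of signatures of admissible loops leading from $0$ to $0$. It is a dilation-invariant subgroup. For words $w$ with $1\le|w|\le N-n_P$, define $\Psi_w$ along any path by
\begin{equation}\label{eq:Psi}
d\Psi_i=P(p_t,m_t)\,dX^i_t,\qquad d\Psi_{wi}=\Psi_w\,dX^i_t,
\end{equation}
with initial values $0$ and with $m_0=0$. By (G2), $\Psi_w$ is a polynomial on $G$ of weight $n_P+|w|$. By \eqref{eq:nP}, only words of length at most five occur. Let $\xi(g)$ be the first level of $g$, and put
\[
\Pi=\big(\xi,\,m,\,(\Psi_w)_w\big).
\]

\begin{theorem}\label{thm:group}
For a good triple, $H=\{g\in G:\Pi(g)=0\}$.
\end{theorem}

\begin{proof}
Call the right-hand side $Z$. Clearly $H\subset Z$. The curve $\Pi(\X_t)$ solves an autonomous triangular system driven by $X$. So for fixed $g'$, the value $\Pi(gg')$ is a polynomial function of $\Pi(g)$. It follows that $Z$ is a subgroup, and that $\Pi(hg)=\Pi(g)$ for $h\in Z$. By (G4), $H=\exp\mathfrak h$ and $Z=\exp\mathfrak z$ for graded subalgebras $\mathfrak h\subset\mathfrak z$.

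We first show that every polynomial on $G$ which is invariant under left multiplication by $Z$ is a polynomial in $\Pi$. Suppose that the differential of $\Pi$ at $\1$ annihilates $Y\in\g$. By the chain rule, $\partial_\varepsilon|_{\varepsilon=0}\Pi(\exp(\varepsilon Y)\exp(tY))=0$ for all $t$, so $Y\in\mathfrak z$. Let $\mathfrak c$ be a graded complement of $\mathfrak z$ in $\g$. Then $\Pi\circ\exp|_{\mathfrak c}$ has injective differential at $0$. By (G3), some of its components are polynomial coordinates on $\mathfrak c$. Also by (G3), the map $(Y,Y')\mapsto\exp Y\exp Y'$ is a polynomial isomorphism $\mathfrak z\times\mathfrak c\to G$. This proves the claim.

Suppose that $\mathfrak h\ne\mathfrak z$, and let $n$ be the lowest degree in which they differ. Choose a non-zero linear form $\chi$ on $\mathfrak z$ which is supported in degree $n$ and vanishes on $\mathfrak h$. By the minimality of $n$, it vanishes on $[\mathfrak z,\mathfrak z]$. Define a polynomial $\Lambda$ of weight $n$ on $G$ by
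\[
\Lambda(\exp Y\exp Y')=\chi(Y),\qquad Y\in\mathfrak z,\ Y'\in\mathfrak c .
\]
Then $\Lambda(hg)=\Lambda(h)+\Lambda(g)$ for $h\in Z$. So each $D_i\Lambda$ is left invariant under $Z$, and hence is a polynomial in $\Pi$. The $\Psi_w$ have weight at least $N-4$, so for reasons of weight
\[
D_i\Lambda=A_i(\xi,m)+\sum_w\Psi_w\,C_{w,i}(\xi).
\]

Along an admissible path all $\Psi_w$ vanish identically, and $\Lambda$ vanishes on $H$. Hence $\sum_iA_i\,d\xi^i$ is null. By Proposition \ref{prop:null} it equals $P\beta+\dd\phi$. Here $\beta$ can be taken of weight $n-n_P\le5$, so it does not involve $m$. For any loop $X$ with signature $g\in Z$, admissible or not, we have $\int\dd\phi=0$. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda(g)=\int P\beta+\sum_{w,i}\int_0^1\Psi_w(\X_t)\,C_{w,i}(X_t)\,dX^i_t .
\end{equation}

Since $X$ is a loop, $X_t=-\int_t^1dX$. So every polynomial in $X_t$ is a linear combination of iterated integrals of $X$ over $[t,1]$. By \eqref{eq:Psi}, the right-hand side of \eqref{eq:Lambda} is then a linear combination of the numbers $\Psi_{w}(g)$ with $|w|=n-n_P$. These vanish because $g\in Z$. Thus $\chi=0$, a contradiction.
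\end{proof}

\subsection{Choice of the triple}\label{sec:choice}

\begin{lemma}\label{lem:choice}
For every $h\in G'$ there is a good triple for which $\Pi(h)=0$.
\end{lemma}

\begin{proof}
Fix a loop $X$ with signature $h$. We choose $F$, $R$ and $Q$ in this order.

\emph{Choice of $F$.} The binary forms $A$ of degree $b-3$ with $\int_XA\,p\,\varpi=0$ form a subspace of codimension at most two. Let $F$ be their greatest common divisor. The multiples of $F$ have codimension $\deg F$, so $\deg F\le2$. The quotients $A/F$ form a space $\mathcal R$ with no common zero on $\mathbb P^1(\C)$. For every $R\in\mathcal R$ we have $v(h)=0$.

\emph{Choice of $R$.} With $F$ fixed, the equation $u(h)=0$ is linear in $Q$. By \eqref{eq:P} and \eqref{eq:Psi}, the equations $\Psi_w(h)=0$ are bilinear in $(Q,R)$. Altogether there are at most $2+d+\dots+d^5\le2d^5$ scalar equations. For given $R$, their solutions $Q$ form a space $\mathcal Q_R$ with
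\[
\dim\mathcal Q_R\ \ge\ (a-2-\deg F)-2d^5\ \ge\ 15 .
\]
We claim that for generic $R\in\mathcal R$, no zero of $R$ is a common zero of $\mathcal Q_R$.

To see this, work over $\C$. Let $U\subset\mathcal R$ be the Zariski open set where $\dim\mathcal Q_R$ is minimal, $R(0,1)\ne0$, and $R$ has simple zeros. It is non-empty by Bertini's theorem. The set of pairs $(R,\omega)\in U\times\mathbb P^1$ with $R(\omega)=0$ is an open subset of a vector bundle over $\mathbb P^1$. So it is irreducible, of dimension $\dim\mathcal R$.

The pairs for which $\omega$ is a common zero of $\mathcal Q_R$ form a closed subset. If this subset were everything, each $Q\in\mathcal Q_R$ would have $\deg R=\deg Q+1$ distinct zeros, and $\mathcal Q_R$ would be zero. Hence it has smaller dimension, and its projection to $U$ is not dense. Real points are Zariski dense, so we can fix a real $R\in U$ outside this projection.

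\emph{Choice of $Q$.} There are distinct real numbers $s_1,\dots,s_5$, not zeros of $F[s]R[s]$, such that the fifteen functionals $Q\mapsto Q[s_j],Q'[s_j],Q''[s_j]$ are independent on $\mathcal Q_R$. Indeed, three independent polynomials have a non-zero Wronskian. We choose $s_1$ away from its zeros, pass to the common kernel of the three functionals at $s_1$, and repeat.

So there are $Q_0,Q_1\in\mathcal Q_R$ with
\[
Q_0[s_j]=Q_0'[s_j]=0,\qquad Q_0''[s_j]=-R[s_j],\qquad Q_1[s_j]=R[s_j].
\]
For small $\varepsilon>0$, the function $(Q_0+\varepsilon Q_1)/R$ has two simple zeros at distance $O(\sqrt\varepsilon)$ from each $s_j$, and it is positive between them. Thus $Q=Q_0+\varepsilon Q_1$ satisfies (i) and (ii) of Definition \ref{def:good}. So does every nearby $Q\in\mathcal Q_R$. By the choice of $R$, the elements of $\mathcal Q_R$ that share a zero with $R$ lie in finitely many proper subspaces. We take a nearby $Q$ outside them.
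\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\xi$ be the first level of $g$, and put $h=g\exp(-\xi)\in G'$. By Lemma \ref{lem:choice} and Theorem \ref{thm:group}, there is a good triple for which $h$ is the signature of an admissible loop leading from $0$ to $0$. Append the straight segment from $0$ to $\xi$. The form $\varpi$ vanishes along this segment, so the state stays at $0$, where $P$ vanishes. The resulting path is admissible, has final state $0$, and has signature $g$. Proposition \ref{prop:singular} gives \eqref{eq:goh}.
\end{proof}

\section{Quotients and the Hopf algebra setting}

The covectors we used see only a small part of the free group. This shows that the rank-two theorem of \cite{LLNPR} fails as soon as the commutator subgroup is allowed to be two-step nilpotent.

\begin{corollary}\label{cor:quotient}
Let $N\ge168$, $\g=\cL^N(\R^2)$ and $\g'=[\g,\g]$. The endpoint map of the rank-two Carnot group with Lie algebra $\g/[\g',[\g',\g']]$ has no regular values.
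\end{corollary}

\begin{proof}
The Heisenberg group has step two, so the homomorphism $(m,\Phi)$ is trivial on $\exp[\g',[\g',\g']]$. By \eqref{eq:heis}, the covector $\lambda$ of Proposition \ref{prop:singular} vanishes on this ideal. It therefore descends to a non-zero covector on the quotient, where \eqref{eq:goh} still holds.
\end{proof}

Finally, let $\mathcal H$ be a connected, graded, locally finite, commutative Hopf algebra. As in \cite[Sec.~4]{BFPP}, smooth rough paths over $\mathcal H$ are Cartan developments in the group $G^N(\mathcal H)$ of truncated characters.

\begin{theorem}\label{thm:hopf}
Suppose that the Lie algebra of primitive elements of the graded dual $\mathcal H^*$ is free on a set $\mathfrak A$ of homogeneous elements, at least two of which have degree one. Let $c$ be the number of non-empty words in $\mathfrak A$ of total degree at most five, and let $N\ge2c+44$. Let $V$ be the span of the elements of $\mathfrak A$ of degree at most $N$.

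Then every $g\in G^N(\mathcal H)$ is the terminal value of the Cartan development $\X$ of a smooth $V$-valued curve, such that one non-zero linear form annihilates $\Ad_{\X_t}(V+[V,V])$ for all $t$.
\end{theorem}

\begin{proof}
The Lie algebra of $G^N(\mathcal H)$ is the free Lie algebra on $\mathfrak A$ modulo degrees above $N$. Identify $V$ with $\R^d$, and give each coordinate and its differential the degree of the corresponding generator as weight. Take $x$ and $y$ of weight one. Facts (G1)--(G4) hold for the weighted dilations; in (G2), the weight now increases by that of $X^i$.

The proofs in Sections \ref{sec:singular}--\ref{sec:null} use only that the weights of $z$ are positive. In \eqref{eq:Psi} and Theorem \ref{thm:group}, the length of a word is replaced by its total degree. There are then at most $c$ functions $\Psi_w$. In Lemma \ref{lem:choice} we get $\dim\mathcal Q_R\ge(a-4)-(c+2)\ge15$, and the rest of the proof is unchanged.
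\end{proof}

The freeness hypothesis holds for quasi-shuffle algebras, by Hoffman's isomorphism \cite[Cor.~3.6]{BFPP}. It also holds for the Butcher--Connes--Kreimer algebra \cite{Foi,Cha}. So Theorem \ref{thm:hopf} applies to quasi-geometric and to branched smooth rough paths with at least two letters of weight one.

\end{document}
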